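\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{introthm}{Theorem}
\theoremstyle{definition}
\newtheorem{expl}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\CO}{\mathrm{CO}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\dd}{\partial}
\newcommand{\dr}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}

\title{The Liouville--Reshetnyak theorem in arbitrary signature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a Lipschitz map whose differential lies almost everywhere in $\SO(p,q)$ is affine. Maps with a given Lipschitz bound satisfy a rigidity estimate of Friesecke--James--M\"uller type with respect to this noncompact group. It follows that a Lipschitz map of pseudo-Riemannian manifolds which preserves the metric and the orientation almost everywhere is smooth. The equation that is elliptic in the Riemannian case is now hyperbolic or ultrahyperbolic. In place of elliptic regularity we prove an $\eps$-regularity theorem near points of maximal gradient, valid for every system of null Lagrangian equations whose linearizations are rigid. We also prove Liouville's theorem on conformal maps, at the bi-Lipschitz level, in every indefinite signature of dimension at least three, for maps preserving the space and time orientations.
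\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Equip $\RR^n$ with a form $\eta=\mathrm{diag}(1,\ldots,1,-1,\ldots,-1)$ of signature $(p,q)$, and let $\SO(p,q)$ be the group of all its isometries of determinant $1$. Consider a locally Lipschitz map $u\colon\Omega\to\RR^n$, defined on a connected open set, such that
\begin{equation}\label{inclusion}
Du(x)\in\SO(p,q)\qquad\text{for almost every }x\in\Omega .
\end{equation}
For $q=0$ there are two basic results:
\begin{enumerate}[(i)]
\item The map $u$ is affine (Reshetnyak \cite{Res}).
\item For an arbitrary map, the $L^2$-distance from $Du$ to a single rotation is controlled by the $L^2$-norm of $\dist(Du,\SO(n))$ (Friesecke, James and M\"uller \cite{FJM}).
\end{enumerate}
The standard proofs start from the Piola identity $\operatorname{div}\cof Du=0$, which together with \eqref{inclusion} gives
\begin{equation}\label{wave}
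\Box u=\sum_{i,j}\eta^{ij}\dd_i\dd_j u=0 .
\end{equation}
For $q=0$ this makes $u$ harmonic and hence smooth. For indefinite $\eta$, equation \eqref{wave} has many nonsmooth Lipschitz solutions, and the argument stops. We show that the conclusions survive.

\begin{introthm}\!\!\footnote{Theorem \ref{thm: flat} in the main text.}\label{A}
Let the signature $(p,q)$ be arbitrary.
\begin{enumerate}[(i)]
\item Every locally Lipschitz solution of \eqref{inclusion} is affine.
\item For $1<r<\infty$ and $L<\infty$ there is a constant $c$ such that, for every cube $Q$ and every $L$-Lipschitz map $u\colon Q\to\RR^n$,
\[
\min_{R\in\SO(p,q)}\|Du-R\|_{L^r(Q)}\le c\,\|\dist(Du,\SO(p,q))\|_{L^r(Q)} .
\]
\end{enumerate}
\end{introthm}

Norms and distances are always Euclidean. The map is not assumed to be injective, and $Du$ may a priori take values in both components of $\SO(p,q)$. The condition on the determinant is necessary, as the fold $x_1\mapsto|x_1|$ shows.

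\begin{introthm}\!\!\footnote{Corollary \ref{cor: manifolds}.}\label{B}
Let $(M,g)$ and $(N,h)$ be smooth oriented pseudo-Riemannian manifolds of the same signature. A locally Lipschitz map $M\to N$ whose differential is almost everywhere an orientation-preserving linear isometry is a smooth local isometry.
\end{introthm}

\textbf{Conformal maps.}
Write $\SO_0(p,q)$ for the identity component of $\SO(p,q)$, and put $\CO_0(p,q)=\RR_{>0}\cdot\SO_0(p,q)$.

\begin{introthm}\!\!\footnote{Theorem \ref{thm: conformal}.}\label{C}
Let $p,q\ge1$ and $n\ge3$, and let $(M,g)$, $(N,h)$ be smooth, space- and time-oriented, of signature $(p,q)$. Let $u\colon M\to N$ be locally Lipschitz. Suppose that in oriented orthonormal frames $Du\in\CO_0(p,q)$ almost everywhere, with conformal factor locally bounded away from zero. Then $u$ is smooth. In particular, on a connected open subset of $\RR^{p,q}$, such a map into $\RR^{p,q}$ is a M\"obius transformation.
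\end{introthm}

\subsection{Systems of null Lagrangian equations}\label{ss: systems}
Theorem \ref{A} is an instance of a general result. Let $G\colon\RR^{m\times n}\to\RR^N$ be a map whose components are \emph{null Lagrangians}, that is, linear combinations of the constant $1$ and of minors. Fix a compact convex set $C\subset\RR^{m\times n}$ such that
\[
K=\{A\in C\mid G(A)=0\}
\]
is nonempty. By a \emph{solution} we mean a locally Lipschitz map with $Du\in K$ almost everywhere. Consider two conditions:
\begin{itemize}
\item[(R)] For every $A\in K$, all smooth solutions of the linearized system $DG(A)[Dw]=0$ are affine.
\item[(U)] A solution on $\RR^n$ which is affine on a half-space is affine.
\end{itemize}

\begin{introthm}\!\!\footnote{Theorems \ref{thm: exact} and \ref{thm: estimate}.}\label{D}
\begin{enumerate}[(i)]
\item If (R) holds, every solution is locally affine on a dense open set.
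\item If (R) and (U) hold, every solution on a connected open set is affine. Moreover, for $1<r<\infty$, every Lipschitz map on a cube $Q$ with $Du\in C$ almost everywhere satisfies
\[
\|Du-(Du)_Q\|_{L^r(Q)}\le c\,\|G(Du)\|_{L^r(Q)},
\]
where $(Du)_Q$ is the mean of $Du$ and $c=c(G,C,r)$.
\end{enumerate}
\end{introthm}

\textbf{Idea of the proof.}
Minors are divergences. Therefore oscillations at a small scale have little effect on the equation seen at a much larger scale. Combined with (R), this shows that if a solution is far from affine only on cubes of side at most $\rho$, then its mean gradient converges at a power rate as the scale grows beyond $\rho$. Now suppose that the limiting gradient has the largest possible norm. By strict convexity of the ball, the deficit in the norm of the mean gradient bounds the variance of the gradient. The variance, raised to a power greater than one, bounds the change of the deficit from one scale to the next. These two bounds force the deficit to vanish. Hence a solution is affine near points where $|Du|$ is almost maximal. Condition (U) then shows that this affine region has no boundary. For $\SO(p,q)$, equation \eqref{wave} is used only to verify (U).

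\subsection{Plan of the paper}
Section \ref{sec: reminder} collects standard facts about minors and Korn's inequality. Section \ref{sec: decay} contains the decay estimate. In Section \ref{sec: extremal} we prove regularity near points of maximal gradient and deduce the qualitative part of Theorem \ref{D}. Its quantitative part is proved in Section \ref{sec: estimate}. In Section \ref{sec: isometries} we check (R) and (U) for $\SO(p,q)$ and obtain Theorems \ref{A} and \ref{B}. Section \ref{sec: conformal} proves Theorem \ref{C} and can be read independently. Signature $(1,1)$ serves as a toy example.

\subsection{Comparison to literature}
In definite signature, Theorem \ref{A} is due to \cite{Res} and, for $r=2$, to \cite{FJM}, where no Lipschitz bound is needed. The Riemannian case of Theorem \ref{B} is \cite[Theorem 1.1]{KMS}. The definite counterparts of Theorem \ref{C} are due to Gehring \cite{Geh}, Reshetnyak \cite{Res} and Lelong-Ferrand \cite{LF}.

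In Lorentzian signature there are rigidity theorems for bijections preserving the causal structure, see \cite{Zee}, \cite{HKM}. They overlap with the Lorentzian case of Theorem \ref{C}. They do not apply to \eqref{inclusion}, where the time orientation may a priori be reversed on an arbitrary measurable set, and there is no causal order when $p,q\ge2$. To our knowledge, Theorems \ref{A}--\ref{C} were not known in general signature, and Theorem \ref{D} is new.

The closest general result is due to Borken \cite{Bor}. He shows that a compact submanifold of matrices satisfies an optimal rigidity estimate if and only if its tangent spaces are rigid and its approximate solutions converge strongly to affine maps. In our setting the second property is what has to be proved. The last step of our argument (Theorem \ref{thm: estimate}) is a version of his theorem, for which we include a short proof.

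Several techniques are borrowed. Working at a point of almost maximal derivative is familiar from Preiss \cite{Pre}, and extreme points play a related role in Kirchheim \cite{Kir}. Lemma \ref{lem: minors}(b) is known, see \cite{BN}, \cite{Zus}. The selection of a cube in Proposition \ref{prop: eps} is a doubling argument as in \cite{PQS}. Difference quotients combined with a null Lagrangian of definite sign, as in Section \ref{sec: conformal}, were used by \v Sver\'ak \cite{Sve} for $2\times2$ matrices.

Our proofs use the Lipschitz bound throughout. We make no claim about Sobolev maps with unbounded gradient.

\section{Reminder: minors and Korn's inequality}\label{sec: reminder}

In Sections \ref{sec: reminder}--\ref{sec: estimate} we work in the setting of Section \ref{ss: systems} and assume (R). The letter $c$ denotes positive constants depending only on $G$, $C$ and the exponents involved. Matrices carry the Frobenius norm.

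\subsection{Notation}
Cubes are open, with sides parallel to the axes. We write $\ell(Q)$ for the side of $Q$, $Q(x,t)$ for the cube with center $x$ and side $t$, and $\frac12Q$ for the concentric cube of half the side. We put
\[
\|f\|_{s,Q}=\Big(\frac1{|Q|}\int_Q|f|^s\Big)^{1/s}.
\]
Fix a smooth function $\varphi\ge0$ of integral $1$, compactly supported in $Q(0,1)$ and positive on the closure of $Q(0,\frac12)$. Let $\varphi_Q$ be its rescaling to $Q$, again of integral $1$. For a Lipschitz map $u$ define
\begin{gather*}
a(Q)=\int\varphi_Q\,Du,\qquad \osc_s(Q)=\|Du-(Du)_Q\|_{s,Q},\\
\beta(Q)=\min_{L\text{ affine}}\ \frac1{\ell(Q)}\sup_Q|u-L| .
\end{gather*}
We write $a(u,Q)$ and $\beta(u,Q)$ when the map has to be specified. Both are continuous under uniform convergence. If $|u-L|\le\eps\,\ell(Q)$ on $Q$, integration by parts gives $|a(Q)-DL|\le c\eps$. Consequently, for $Q'\subset Q$,
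\begin{equation}\label{nested}
\beta(Q')\le\frac{\ell(Q)}{\ell(Q')}\beta(Q),\qquad |a(Q')-a(Q)|\le c\,\frac{\ell(Q)}{\ell(Q')}\beta(Q).
\end{equation}

\subsection{Minors}
Minors are weakly continuous \cite{Ball}: if $u_j\to u$ locally uniformly with bounded gradients, then $G(Du_j)\to G(Du)$ weakly$^*$ in $L^\infty$. Since $C$ is convex, locally uniform limits of solutions are solutions. So are the rescalings $y\mapsto (u(x+ty)-u(x))/t$ of a solution. We will use the expansion
\begin{equation}\label{expansion}
G(A+B)=G(A)+DG(A)[B]+N_A(B).
\end{equation}
Here $N_A(B)$ is a linear combination of minors of $B$ of order at least $2$, with coefficients polynomial in $A$. From now on,
\[
\alpha=\frac1{2n}.
\]

\begin{lem}\label{lem: minors}
Let $J$ be a minor of order $k\ge2$, let $w$ be Lipschitz on the unit cube $Q$, and let $\psi\in C_c^\infty(Q)$. Then
\[
\mathrm{(a)}\ \Big|\int\psi\,J(Dw)\Big|\le c_\psi\int_Q|w|\,|Dw|^{k-1},\qquad
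\mathrm{(b)}\ \Big|\int\psi\,J(Dw)\Big|\le c_\psi\|w\|^k_{C^{0,1-\alpha}(Q)} .
\]
\end{lem}

\begin{proof}
After renumbering components, the integral is
\[
I(w)=\pm\int\psi\,\dr w^1\wedge\cdots\wedge\dr w^k\wedge\gamma
\]
with $\gamma$ a constant $(n-k)$-form. One integration by parts gives (a).

For (b), normalize the H\"older norm to be $1$ and let $w_t$ be the mollification of $w$ at scale $t\le t_0=t_0(\psi)$. On the support of $\psi$ we have $|Dw_t|+|\dd_tw_t|\le ct^{-\alpha}$. Differentiating in $t$ and integrating by parts,
\[
\frac{\dr}{\dr t}I(w_t)=\sum_{i=1}^k\pm\int(\dd_tw_t^i)\,\dr\psi\wedge\bigwedge_{j\ne i}\dr w_t^j\wedge\gamma .
\]
This is bounded by $c_\psi t^{-k\alpha}$, which is integrable at $0$ because $k\alpha\le\frac12$. Since $|I(w_{t_0})|\le c_\psi$ and $I(w_t)\to I(w)$ as $t\to0$, we obtain (b).
\end{proof}

\subsection{Korn's inequality}
Apply (R) to quadratic maps. It says that for $A\in K$ a symmetric bilinear map $H\colon\RR^n\times\RR^n\to\RR^m$ is determined by the vectors $DG(A)[H(e_i,\cdot)]$, $i=1,\ldots,n$. By compactness this remains true, with uniform bounds, for $A$ in a neighborhood $U$ of $K$. Thus there are uniformly bounded linear maps $\Lambda_A$, $A\in U$, such that for every distribution $w$
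\begin{equation}\label{prolongation}
D^2w=\Lambda_A\,D\big(DG(A)[Dw]\big).
\end{equation}
Recall the inequality of Ne\v cas \cite{Nec}: on the unit cube, $\|f-f_Q\|_{L^s}\le c\|Df\|_{W^{-1,s}}$ for $1<s<\infty$. Together with \eqref{prolongation} it yields, for $A\in U$, any cube $Q$ and any constant $b\in\RR^N$,
\begin{equation}\label{Korn}
\|Dw-(Dw)_Q\|_{s,Q}\le c\,\|DG(A)[Dw]-b\|_{s,Q}.
\end{equation}

\begin{lem}\label{lem: nonlinear Korn}
If $Du\in C$ almost everywhere on $Q$ and $1<s<\infty$, then
\[
\osc_s(Q)\le c\big(\|G(Du)\|_{s,Q}+\osc_{2s}(Q)^2\big).
\]
\end{lem}

\begin{proof}
Use \eqref{expansion} with $A=(Du)_Q\in C$ and $B=Du-A$, noting that $|N_A(B)|\le c|B|^2$. If $A\in U$, the claim follows from \eqref{Korn}. Averaging \eqref{expansion} gives
\begin{equation}\label{mean near K}
|G(A)|\le\|G(Du)\|_{1,Q}+c\osc_2(Q)^2 .
\end{equation}
If $A\notin U$, then $|G(A)|$ is bounded below by a positive constant. The claim then follows from \eqref{mean near K}, since $\osc_s(Q)$ is bounded above.
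\end{proof}

\section{Decay above the largest rough scale}\label{sec: decay}

\begin{lem}\label{lem: gap}
There is $\delta>0$ with the following property. If $u$ is a solution on a cube $Q$ with $\beta(Q)>0$ and
\begin{equation}\label{dominant}
\ell(Q')^\alpha\beta(Q')\le2\,\ell(Q)^\alpha\beta(Q)\qquad\text{for all cubes }Q'\subset Q,
\end{equation}
then $\beta(Q)>\delta$.
\end{lem}

\begin{proof}
Otherwise there are solutions $u_j$ on the unit cube $Q$ satisfying \eqref{dominant}, with $0<\beta_j=\beta(u_j,Q)\to0$. Let $L_j$ be a best affine approximation of $u_j$. Put $A_j=DL_j$ and $w_j=(u_j-L_j)/\beta_j$. Then
\[
|w_j|\le1,\qquad\beta(w_j,Q)=1,\qquad\beta(w_j,Q')\le2\,\ell(Q')^{-\alpha}.
\]
Join $Q'$ to $Q$ by a chain of nested cubes whose sides double at each step, except possibly the last. Summing \eqref{nested} along the chain gives $|a(w_j,Q')|\le c\,\ell(Q')^{-\alpha}$. Hence $w_j$ varies by at most $c\,\ell(Q')^{1-\alpha}$ on $Q'$. So the $w_j$ are bounded in $C^{0,1-\alpha}(Q)$, and a subsequence converges uniformly to a map $w$ with $\beta(w,Q)=1$. Since $|A_j-a(u_j,Q)|\le c\beta_j$, we may also assume $A_j\to A\in C$.

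Dividing the equation $G(Du_j)=0$ by $\beta_j$, we get
\[
0=\beta_j^{-1}G(A_j)+DG(A_j)[Dw_j]+\beta_j^{-1}N_{A_j}(\beta_jDw_j).
\]
The last term tends to zero in distributions by Lemma \ref{lem: minors}(b). The middle term tends to $DG(A)[Dw]$. Therefore the constants $\beta_j^{-1}G(A_j)$ converge. It follows that $A\in K$ and that $DG(A)[Dw]$ is constant. By \eqref{prolongation}, $w$ is affine, which contradicts $\beta(w,Q)=1$.
\end{proof}

Fix this $\delta$ and call a cube \emph{rough} if $\beta(Q)>\delta$.

\begin{prop}\label{prop: decay}
Let $u$ be a solution on a cube $Q_0$, and suppose that every rough cube in $Q_0$ has side at most $\rho$. Then
\[
\beta(Q_0)\le c\,\big(\rho/\ell(Q_0)\big)^\alpha .
\]
In particular, if $Q_0$ contains no rough cube, $u$ is affine on $Q_0$.
\end{prop}

\begin{proof}
Since $Du\in C$, we have $\beta\le c$ on all cubes, so $S=\sup_{Q\subset Q_0}\ell(Q)^\alpha\beta(Q)$ is finite. If $S>0$, choose $Q$ with $\ell(Q)^\alpha\beta(Q)\ge S/2$. This cube satisfies \eqref{dominant}, so it is rough. Thus $\ell(Q)\le\rho$ and $S\le c\rho^\alpha$.
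\end{proof}

\section{Regularity near points of maximal gradient}\label{sec: extremal}

\subsection{A superlinear estimate}

\begin{lem}\label{lem: superlinear}
There is $\kappa>0$ such that every solution on a cube $Q$ satisfies
\[
|a(Q)-a(\tfrac12Q)|\le c\,\theta^{1+\kappa},\qquad\text{where }\theta=\osc_2(Q)^2 .
\]
\end{lem}

\begin{proof}
We may take $Q$ to be the unit cube. We may also assume that $\theta$ is small, since the left side is bounded. Then $A=(Du)_Q$ lies in $U$ by \eqref{mean near K}. Let $w=u-Ax-b$, with $b$ chosen so that $w$ has mean zero.

Fix $s\in(1,2)$ with $s\ge2n/(n+2)$. By the Sobolev--Poincar\'e inequality, Lemma \ref{lem: nonlinear Korn} and the boundedness of $Dw$,
\[
\|w\|_{2,Q}\le c\osc_s(Q)\le c\osc_{2s}(Q)^2\le c\,\theta^{1/s}.
\]
The function $\varphi_Q-\varphi_{\frac12Q}$ has integral zero, so it is the divergence of a fixed vector field $\Phi\in C^\infty_c(Q,\RR^n)$. Hence $a(Q)-a(\frac12Q)=-\langle D^2w,\Phi\rangle$. By \eqref{expansion} and \eqref{prolongation}, $D^2w=-\Lambda_AD\big(N_A(Dw)\big)$. Lemma \ref{lem: minors}(a) now gives
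\[
|a(Q)-a(\tfrac12Q)|\le c\int_Q|w|\,|Dw|\le c\,\theta^{1/s+1/2}.
\]
Take $\kappa=1/s-1/2$.
\end{proof}

\subsection{The deficit}
Fix $M\le\max_{A\in C}|A|$. For a solution with $|Du|\le M$ almost everywhere, define the \emph{deficit}
\[
d(Q)=M^2-|a(Q)|^2\ge0 .
\]
We have $\int\varphi_Q|Du-a(Q)|^2=\int\varphi_Q|Du|^2-|a(Q)|^2\le d(Q)$, and therefore
\begin{equation}\label{variance}
\osc_2(\tfrac12Q)^2\le c\,d(Q).
\end{equation}

\begin{lem}\label{lem: Liouville}
Let $u$ be a solution on $\RR^n$ with $|Du|\le M$ and $d(Q(0,T))=O(T^{-\alpha})$ as $T\to\infty$. Then $u$ is affine.
\end{lem}

\begin{proof}
Put $d_k=d(Q(0,2^k))$. Lemma \ref{lem: superlinear} and \eqref{variance} give $d_k\le d_{k+1}+c\,d_{k+2}^{1+\kappa}$. Since $d_k\to0$, it follows that
\[
d_j\le c\sum_{i\ge j}d_i^{1+\kappa}.
\]
Let $m_k=\sup_{j\ge k}2^{\alpha(j-k)}d_j$. By hypothesis $m_k=O(2^{-\alpha k})$. For $j\ge k$ the last inequality gives $d_j\le c\,m_k^{1+\kappa}2^{-\alpha(j-k)}$, that is, $m_k\le c\,m_k^{1+\kappa}$. Hence $m_k=0$ for large $k$. By \eqref{variance}, $Du$ is constant on arbitrarily large cubes.
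\end{proof}

\begin{prop}\label{prop: eps}
There is $\eps=\eps(G,C,M)>0$ such that a solution on a cube $Q$ with
\[
|Du|\le M,\qquad\beta(Q)\le\eps,\qquad d(Q)\le\eps
\]
is affine on $\frac12Q$.
\end{prop}

\begin{proof}
Suppose that $u_j$ are counterexamples on $Q=Q(0,1)$, with $\eps_j\to0$. By \eqref{nested}, every rough cube of $u_j$ has side at most $\eps_j/\delta$. By Proposition \ref{prop: decay}, there is a rough cube $P\subset\frac12Q$.

\textbf{Choice of a cube.}
Suppose there is a rough cube $P'\subset Q$ with $\ell(P')\ge2\ell(P)$ whose center is within $\sqrt{\ell(P')}$ of the center of $P$, in the maximum norm. Then replace $P$ by $P'$ and repeat. The sides at least double at each step and never exceed $\eps_j/\delta$. So the process stops, and the center moves by at most $c\sqrt{\eps_j}$ in total. Denote the final cube by $Q(x_j,\rho_j)$. For large $j$ we have $Q(x_j,\frac14)\subset Q$.

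Let $t\le\frac14$ and let $P'\subset Q(x_j,t)$ be rough. Since the process has stopped, either $\ell(P')<2\rho_j$ or $\sqrt{\ell(P')}<t$. Proposition \ref{prop: decay} therefore gives
\begin{equation}\label{two-sided}
\beta(u_j,Q(x_j,t))\le c\big((\rho_j/t)^\alpha+t^\alpha\big).
\end{equation}

\textbf{The deficit around this cube.}
Put $t_j=\sqrt{\eps_j}$, so that $\rho_j/t_j\to0$, and fix $T\ge1$. Sum \eqref{nested} and \eqref{two-sided} over dyadic scales between $T\rho_j$ and $t_j$. Then compare $Q(x_j,t_j)$ with $Q$ directly by \eqref{nested}. For large $j$ this gives
\[
|a(u_j,Q(x_j,T\rho_j))-a(u_j,Q)|\le c\big(T^{-\alpha}+t_j^\alpha+\eps_j/t_j\big).
\]
Hence the deficit of $u_j$ on $Q(x_j,T\rho_j)$ is at most $cT^{-\alpha}+o(1)$ as $j\to\infty$.

\textbf{The limit.}
A subsequence of the maps $y\mapsto(u_j(x_j+\rho_jy)-u_j(x_j))/\rho_j$ converges locally uniformly to a solution $\bar u$ on $\RR^n$. It satisfies $|D\bar u|\le M$, and its deficit on $Q(0,T)$ is at most $cT^{-\alpha}$ for all $T\ge1$. By Lemma \ref{lem: Liouville}, $\bar u$ is affine. But $Q(x_j,\rho_j)$ is rough, so $\beta(\bar u,Q(0,1))\ge\delta$. This is a contradiction.
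\end{proof}

\subsection{Rigidity of exact solutions}

\begin{thm}\label{thm: exact}
Assume (R). Then every solution is locally affine on a dense open set. If (U) holds as well, every solution on a connected open set $\Omega$ is affine.
\end{thm}

\begin{proof}
Let $M=\operatorname{ess\,sup}_\Omega|Du|$ and take $\eps$ from Proposition \ref{prop: eps}. Choose a point $x$ of differentiability with $M^2-|Du(x)|^2<\eps$. As $t\to0$ we have $\beta(Q(x,t))\to0$ and $a(Q(x,t))\to Du(x)$. By Proposition \ref{prop: eps}, $u$ agrees near $x$ with an affine map $L$, and $M^2-|DL|^2<\eps$. The same argument applies in any open subset of $\Omega$, which proves the first claim.

Now assume (U), and let $\Omega_0$ be the interior of $\{u=L\}$. Suppose that $\Omega_0\ne\Omega$. Since $\Omega$ is connected, there is a ball $B\subset\Omega_0$ whose boundary contains a point $y\in\Omega\setminus\Omega_0$. Along some sequence $t_j\to0$, the maps $z\mapsto(u(y+t_jz)-u(y))/t_j$ converge to a solution on $\RR^n$. This solution equals $z\mapsto DL\,z$ on a half-space, and hence everywhere by (U). So Proposition \ref{prop: eps} applies to $Q(y,t_j)$ for large $j$, and $u$ is affine on a cube centered at $y$. This cube meets $B$, so $u=L$ on it. Then $y\in\Omega_0$, a contradiction.
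\end{proof}

\section{The rigidity estimate}\label{sec: estimate}

In this section we assume (R) and (U). All maps satisfy $Du\in C$ almost everywhere unless stated otherwise. We write $e(Q)=\|G(Du)\|_{1,Q}$.

\begin{prop}\label{prop: compactness}
For every $\eps>0$ there is $\gamma>0$ such that $e(Q)\le\gamma$ implies $\osc_1(Q)\le\eps$.
\end{prop}

\begin{proof}
For a cube $P$, let $L_P$ be the affine map with the same mean value and mean gradient as $u$ on $P$. A uniform limit of maps with $e(P)\to0$ is a solution, by weak continuity of minors, and so it is affine by Theorem \ref{thm: exact}. By compactness and scaling, there is a positive nondecreasing function $\omega$ with $\omega(\gamma)\to0$ as $\gamma\to0$, such that
\begin{equation}\label{modulus}
e(P)\le\gamma\quad\Longrightarrow\quad\frac1{\ell(P)}\sup_P|u-L_P|+\dist((Du)_P,K)\le\omega(\gamma).
\end{equation}

Consider maps $u_j$ on the unit cube $Q$ whose errors $e_j=\|G(Du_j)\|_{1,Q}$ tend to zero. After passing to a subsequence, $(Du_j)_Q\to A\in K$. It suffices to show that $Du_j\to A$ in measure. Fix a small $\tau>0$ and put $\gamma_j=\sqrt{e_j}+1/j$.

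\textbf{Stopping cubes.}
Let $\mathcal P_j$ be the family of maximal dyadic subcubes $P$ of $Q$ for which
\[
|(Du_j)_P-A|>\tau\qquad\text{or}\qquad e(P)>\gamma_j .
\]
For large $j$, the cube $Q$ is not in $\mathcal P_j$. Outside $\bigcup\mathcal P_j$ we have $|Du_j-A|\le\tau$ almost everywhere. The parent of a cube $P\in\mathcal P_j$ satisfies neither inequality. Hence $e(P)\le2^n\gamma_j$. Moreover, \eqref{modulus} for the parent and the divergence theorem on $P$ give $|(Du_j)_P-A|\le\tau+c\,\omega(\gamma_j)\le2\tau$ for large $j$.

\textbf{Removing the fine scales.}
Put $\omega_j=\omega(2^n\gamma_j)$. For $P\in\mathcal P_j$ choose $\psi_P\in C_c^\infty(P)$ with values in $[0,1]$, equal to $1$ off a subset of $P$ of measure at most $c\sqrt{\omega_j}\,|P|$, and with $|D\psi_P|\le c/(\sqrt{\omega_j}\,\ell(P))$. Set
\[
v_j=u_j+\sum_{P\in\mathcal P_j}\psi_P\,(L_P-u_j).
\]
By \eqref{modulus} the maps $v_j$ are uniformly Lipschitz, although $Dv_j$ need not lie in $C$. Also $(Dv_j)_Q=(Du_j)_Q$. Off a set of measure $o(1)$, the gradient $Dv_j$ equals $(Du_j)_P$ on each $P\in\mathcal P_j$ and equals $Du_j$ elsewhere. Thus $|Dv_j-A|\le2\tau$ off a set of measure $o(1)$, and $G(Dv_j)\to0$ in measure. From \eqref{Korn} and \eqref{expansion},
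\[
\|Dv_j-A\|_{2,Q}\le o(1)+c\,\big\||Dv_j-A|^2\big\|_{2,Q}\le o(1)+2c\tau\,\|Dv_j-A\|_{2,Q}.
\]
If $2c\tau<1$, it follows that $Dv_j\to A$ in $L^2$.

Consequently the cubes of $\mathcal P_j$ with $|(Du_j)_P-A|>\tau$ have total measure $o(1)$. Those with $e(P)>\gamma_j$ have total measure at most $e_j/\gamma_j\to0$. So $|Du_j-A|\le\tau$ off a set of measure $o(1)$. Since $\tau$ can be arbitrarily small, we are done.
\end{proof}

\begin{thm}\label{thm: estimate}
Assume (R) and (U), and let $1<r<\infty$. If $Du\in C$ almost everywhere on a cube $Q$, then $\osc_r(Q)\le c\,\|G(Du)\|_{r,Q}$.
\end{thm}

\begin{proof}
Put $g=|G(Du)|$. Taking suprema over dyadic subcubes $P$ of $Q$ containing $x$, define
\[
\mathcal M_sf(x)=\sup_P\|f\|_{s,P},\qquad F(x)=\sup_P\osc_1(P).
\]
We use two classical facts. The operator $\mathcal M_s$ is bounded on $L^r(Q)$ for $1\le s<r$. The Fefferman--Stein inequality \cite{FS}, in its local dyadic form, gives $\osc_t(P)\le c\|F\|_{t,P}$ for $1<t<\infty$ and dyadic $P$.

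Fix $s\in(1,r)$ and $\eps>0$. Proposition \ref{prop: compactness} and the boundedness of $Du$ give $\osc_1(P)\le\eps+c_\eps e(P)$ for all $P$. Since $F$ is bounded, we get, with a new constant $c_\eps$,
\[
F^2\le\eps F+c_\eps\mathcal M_1g .
\]
By Lemma \ref{lem: nonlinear Korn} and the Fefferman--Stein inequality with $t=2s$, we have $\osc_1(P)\le c(\|g\|_{s,P}+\|F^2\|_{s,P})$. Therefore
\[
F\le c\big(\mathcal M_sg+\eps\,\mathcal M_sF+c_\eps\mathcal M_s\mathcal M_1g\big),
\]
with $c$ independent of $\eps$. Take $L^r$-norms and choose $\eps$ small enough to absorb the middle term. This gives $\osc_r(Q)\le c\|F\|_{r,Q}\le c\|g\|_{r,Q}$.
\end{proof}

\section{Isometries of pseudo-Riemannian metrics}\label{sec: isometries}

\begin{expl}[Toy example: signature $(1,1)$]\label{ex: toy}
In null coordinates $(z,t)$, the group $\SO(1,1)$ consists of the matrices $\mathrm{diag}(\lambda,\lambda^{-1})$ with $\lambda\ne0$. A solution of \eqref{inclusion} thus has the form $u=(f(z),g(t))$. Every map of this form satisfies \eqref{wave}, however rough $f$ and $g$ are. It is the remaining nonlinear equation $f'(z)g'(t)=1$ that makes $u$ affine.
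\end{expl}

\subsection{The flat case}
Define a vector of null Lagrangians on $\RR^{n\times n}$ by
\begin{equation}\label{G}
G(A)=(\cof A-\eta A\eta,\ \det A-1).
\end{equation}
If $\det A=1$, then $\cof A=A^{-T}$, and $A^{-T}=\eta A\eta$ is equivalent to $A^T\eta A=\eta$. So the zero set of $G$ is $\SO(p,q)$.

\begin{lem}\label{lem: R}
The system \eqref{G} satisfies (R).
\end{lem}

\begin{proof}
For $A\in\SO(p,q)$ and any matrix $b$,
\[
DG(A)[Ab]=\big(A^{-T}((\operatorname{tr}b)\,\mathrm{id}-b^T-\eta b\eta),\ \operatorname{tr}b\big).
\]
This vanishes only if $\eta b$ is skew-symmetric. So if $DG(A)[Dw]=0$, the map $\eta A^{-1}w$ has a skew-symmetric gradient. Its second derivative is then a tensor symmetric in one pair of indices and skew in another, and hence zero.
\end{proof}

\begin{lem}\label{lem: U}
Suppose that Theorem \ref{A}(i) holds in all signatures of dimension $n-2$. Then a Lipschitz solution of \eqref{inclusion} on $\RR^n$ which is affine on a half-space is affine.
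\end{lem}

\begin{proof}
Composing with affine isometries, we may assume that $u(x)=x$ on $\{\nu(x)<0\}$, where $\nu$ is a nonzero covector. The Piola identity and $\cof Du=\eta\,Du\,\eta$ give \eqref{wave}.

\textbf{Case 1: $\nu$ is not null.}
We use Holmgren's theorem in the following form \cite[Theorem 8.6.8]{Hor}. If a distribution on $\RR^n$ solves a constant-coefficient equation and vanishes on a convex open set that meets every characteristic hyperplane, then it is zero. No characteristic hyperplane of $\Box$ is parallel to $\ker\nu$, so each one meets $\{\nu<0\}$. Hence $u(x)=x$ everywhere.

\textbf{Case 2: $\nu$ is null.}
Choose linear coordinates $(z,y,t)\in\RR\times\RR^{n-2}\times\RR$, the same in the source and the target, such that
\[
t=\nu(x),\qquad\eta=2\,\dr z\,\dr t+\eta'(\dr y,\dr y),
\]
where $\eta'$ is the standard form of signature $(p-1,q-1)$. Then $\Box=2\dd_z\dd_t+\Box'$, where $\Box'$ acts in $y$.

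Let $f$ be an entry of $Du-\mathrm{id}$. It is bounded, vanishes for $t<0$, and satisfies $\Box f=0$. Its Fourier transform $\hat f(k_0,k,t)$ in the variables $(z,y)$ satisfies
\[
\dd_t\Big(e^{it\,\eta'(k,k)/(2k_0)}\hat f\Big)=0\qquad\text{on }\{k_0\ne0\}.
\]
Since $\hat f=0$ for $t<0$, it is supported in $\{k_0=0\}$. Pairing $f$ with a test function of $(y,t)$ thus gives a bounded function of $z$ with Fourier transform supported at $0$, which is a constant. So $\dd_zDu=0$. This means that $\dd_zu$ is constant, and so $\dd_zu=e_z$.

Write $u=(u^z,u^y,u^t)$. An isometry fixing $e_z$ preserves the covector $\eta(e_z,\cdot)=\dr t$, so $u^t=t$. Thus $Du$ is block triangular with diagonal blocks $1$, $D_yu^y$, $1$, and $D_yu^y\in\SO(p-1,q-1)$ almost everywhere. The map $u^y$ does not depend on $z$. By Fubini's theorem and the hypothesis, it is affine in $y$ for almost every $t$, and so for every $t$ by continuity:
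\[
u^y=R(t)y+b(t).
\]
Since $u$ is Lipschitz in $t$ uniformly in $y$, the matrix $R(t)$ is constant, and therefore $R=\mathrm{id}$.

The remaining entries of the equation $Du^T\eta\,Du=\eta$ read
\[
D_yu^z=-\eta'(b'(t),\cdot),\qquad2\,\dd_tu^z=-\eta'(b'(t),b'(t)).
\]
By the first, $u^z$ is affine in $y$ for almost every $t$, with slope determined by $b'(t)$. The Lipschitz bound again forces this slope to be independent of $t$, so $b'=0$. By the second, $\dd_tu^z=0$. Hence $Du=\mathrm{id}$.
\end{proof}

\begin{thm}\label{thm: flat}
In every signature, locally Lipschitz solutions of \eqref{inclusion} are affine, and the estimate of Theorem \ref{A}(ii) holds.
\end{thm}

\begin{proof}
We use induction on $n$, the cases $n\le1$ being trivial. Let $G$ be as in \eqref{G}, and let $C$ be a large closed ball in $\RR^{n\times n}$. Conditions (R) and (U) hold by Lemmas \ref{lem: R} and \ref{lem: U}. Theorem \ref{thm: exact}, applied on balls compactly contained in $\Omega$, proves the first claim.

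On $C$ we have $|G(A)|\le c\dist(A,\SO(p,q))$. So Theorem \ref{thm: estimate} gives the required bound with $(Du)_Q$ in place of $R$. Finally,
\[
\dist((Du)_Q,\SO(p,q))\le\osc_r(Q)+\|\dist(Du,\SO(p,q))\|_{r,Q},
\]
so we may replace $(Du)_Q$ by a nearest element of $\SO(p,q)$.
\end{proof}

\subsection{Curved metrics}

\begin{cor}\label{cor: manifolds}
A map $u\colon M\to N$ as in Theorem \ref{B} is a smooth local isometry.
\end{cor}

\begin{proof}
Work in charts, on a relatively compact set. Let $E$ and $E'$ be the matrices of smooth oriented orthonormal frames on $M$ and $N$. Then $E'(u(x))^{-1}Du(x)E(x)\in\SO(p,q)$ almost everywhere. For a point $x_0$ put
\[
v(y)=E'(u(x_0))^{-1}u(x_0+E(x_0)y).
\]
These maps are Lipschitz uniformly in $x_0$, and $\dist(Dv,\SO(p,q))\le ct$ on $Q(0,t)$. By Theorem \ref{thm: flat}, the mean square oscillation of $Du$ on every small ball of radius $t$ is at most $ct^2$. By Campanato's criterion \cite{Cam}, $Du$ is locally Lipschitz.

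We may now differentiate $u^*h=g$ almost everywhere. The usual computation with the Christoffel symbols $\Gamma$ of $g$ and $\Gamma'$ of $h$ gives
\[
\dd_i\dd_ju^a=\Gamma^k_{ij}\,\dd_ku^a-\Gamma'^a_{bc}(u)\,\dd_iu^b\,\dd_ju^c .
\]
So $u\in C^k$ implies $u\in C^{k+1}$ for every $k\ge1$, and $u$ is smooth.
\end{proof}

\begin{rem}
The corollary applies to Lipschitz maps preserving almost everywhere any smooth structure whose structure group lies in some $\SO(p,q)$. Examples are $\mathrm U(k,l)$, $\mathrm{Sp}(k,l)$, $\SO(k,\mathbb C)$ and the split form of $G_2$.
\end{rem}

\section{Conformal maps}\label{sec: conformal}

Conformal maps do not satisfy (R), because there are quadratic conformal vector fields. On the identity component of the conformal group, however, there is a null Lagrangian of definite sign. It comes from the fact that a positive $p$-plane and a negative $q$-plane are always transverse. In this section $p,q\ge1$ and $n\ge3$.

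\begin{expl}[Toy example, continued]
In Example \ref{ex: toy}, any pair of increasing bi-Lipschitz functions $f,g$ gives a map with $Du\in\CO_0(1,1)$. So the assumption $n\ge3$ is needed.
\end{expl}

\subsection{A null Lagrangian of definite sign}
We identify $n$-forms on $\RR^n$ with numbers. For constant forms $\xi,\zeta$ of positive degrees adding up to $n$, put
\[
T_{\xi,\zeta}(A,B)=(A^*\xi-B^*\xi)\wedge(A^*\zeta-B^*\zeta).
\]
Let $\mathcal T$ be the linear span of these functions. It is finite-dimensional.

\begin{lem}\label{lem: positivity}
For every compact set $K\subset\CO_0(p,q)$ there are $T\in\mathcal T$ and $c>0$ such that $T(A,B)\ge c|A-B|^2$ for all $A,B\in K$.
\end{lem}

\begin{proof}
Every $T\in\mathcal T$ satisfies $T(A,B)=\det A\cdot T(\mathrm{id},BA^{-1})$. So it suffices to achieve $T(\mathrm{id},S)\ge c|S-\mathrm{id}|^2$ for $S$ in a given compact subset of $\CO_0(p,q)$.

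\textbf{The sign.}
Write $y=(y_+,y_-)\in\RR^p\times\RR^q$. For a $p\times q$ matrix $X$ of operator norm at most $1$, let
\[
\pi_+(y)=y_+-Xy_-,\qquad\pi_-(y)=y_--X^Ty_+ .
\]
Let $\xi_X$ and $\zeta_X$ be the pullbacks by $\pi_+$ and $\pi_-$ of the volume forms of $\RR^p$ and $\RR^q$. Then
\[
\Delta_X(A,B)=A^*\xi_X\wedge B^*\zeta_X
\]
is the determinant of the linear map $y\mapsto(\pi_+Ay,\pi_-By)$.

If $\|X\|<1$, then $\eta$ is negative definite on $\ker\pi_+$ and positive definite on $\ker\pi_-$. For $A,B\in\CO_0(p,q)$ the numbers $\eta(Ay,Ay)$ and $\eta(By,By)$ have the same sign, so $\Delta_X(A,B)\ne0$. Since $\Delta_0(\mathrm{id},\mathrm{id})=1$, connectedness gives $\Delta_X(A,B)>0$. By continuity $\Delta_X(A,B)\ge0$ when $\|X\|=1$.

Now take $X=ef^T$ with unit vectors $e\in\RR^p$, $f\in\RR^q$, and let $v=(e,f)$. The form $\eta$ is semidefinite on each of the two kernels, and the null vectors in each form the line $\RR v$. In particular $\xi_X\wedge\zeta_X=0$. So for $\lambda>0$ and $R\in\SO_0(p,q)$,
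\begin{equation}\label{sign}
-T_{\xi_X,\zeta_X}(\mathrm{id},\lambda R)=\Delta_X(\mathrm{id},\lambda R)+\Delta_X(\lambda R,\mathrm{id})\ge\lambda^q\Delta_X(\mathrm{id},R)\ge0 .
\end{equation}
Moreover, $\Delta_X(\mathrm{id},R)=0$ only if $v$ is an eigenvector of $R$.

\textbf{Nondegeneracy modulo scalars.}
Let $\Psi(R)$ be the average of $\Delta_{ef^T}(\mathrm{id},R)$ over all $e,f$. For $n\ge3$ the null cone is not contained in a finite union of proper subspaces. Hence a matrix having every null vector as an eigenvector is scalar. So $\Psi$ vanishes on $\SO_0(p,q)$ only at $\pm\mathrm{id}$. Here $-\mathrm{id}$ belongs to $\SO_0(p,q)$ only if $p$ and $q$ are even, and then $\Psi(-R)=\Psi(R)$.

To find the Hessian of $\Psi$ at $\mathrm{id}$, extend $f=f_1$ to an orthonormal basis $f_1,\ldots,f_q$. Put $x_j=(Xf_j,f_j)$, so that $x_1=v$ and $x_j=(0,f_j)$ for $j\ge2$. The $x_j$ span $\ker\pi_+$, and $f_i\cdot\pi_-(y)=-\eta(x_i,y)$. Therefore
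\[
\Delta_X(\mathrm{id},R)=\det\big(-\eta(x_i,Rx_j)\big)_{i,j=1}^q .
\]
Let $R=\exp b$ with $b\in\mathfrak{so}(p,q)$, and put $c_j=-\eta(x_j,bv)$ for $j\ge2$. The $(1,1)$ entry of this matrix is $\frac12\eta(bv,bv)+O(|b|^3)$. The $(j,1)$ and $(1,j)$ entries are $c_j+O(|b|^2)$ and $-c_j+O(|b|^2)$. The remaining block is $\mathrm{id}+O(|b|)$. Using $\eta(bv,v)=0$, we obtain
\[
\Delta_X(\mathrm{id},\exp b)=\tfrac12\eta(bv,bv)+\sum_{j\ge2}c_j^2+O(|b|^3)=\tfrac12\dist(bv,\RR v)^2+O(|b|^3).
\]
The average of the quadratic term vanishes only if $b$ is scalar, that is, if $b=0$. So the Hessian is positive definite.

Let $T_1\in\mathcal T$ be the average of $-T_{\xi_X,\zeta_X}$ over $e,f$. Let $Z$ be the set of matrices $\mu\,\mathrm{id}$, where $\mu\in\RR$ if $n$ is even and $\mu\ge0$ if $n$ is odd. By \eqref{sign} and the properties of $\Psi$, on compact subsets of $\CO_0(p,q)$ we have
\[
T_1(\mathrm{id},S)\ge c\dist(S,Z)^2 .
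\]

\textbf{The scalar direction.}
Let $T_0=T_{\xi,\zeta}$ with $\xi=\dr y_1$ and $\zeta=\dr y_2\wedge\cdots\wedge\dr y_n$. For $\mu\,\mathrm{id}\in Z$,
\[
T_0(\mathrm{id},\mu\,\mathrm{id})=(1-\mu)(1-\mu^{n-1})\ge c(1-\mu)^2 .
\]
Let $\mu\,\mathrm{id}$ be the point of $Z$ nearest to $S$, at distance $\epsilon$. Then
\[
T_0(\mathrm{id},S)\ge c(1-\mu)^2-c'\epsilon\,(|1-\mu|+\epsilon).
\]
So $T=T_0+kT_1$ has the required property for large $k$.
\end{proof}

\subsection{Smoothness}

\begin{thm}\label{thm: conformal}
A map $u\colon M\to N$ as in Theorem \ref{C} is smooth.
\end{thm}

\begin{proof}
\textbf{Step 1: $u\in W^{2,2}_{\mathrm{loc}}$.}
Fix $x_0\in M$. Choose charts in which the oriented orthonormal frames $E,E'$ satisfy $E(x_0)=E'(u(x_0))=\mathrm{id}$. Near $x_0$ we have $Du(x)=E'(u(x))S(x)E(x)^{-1}$. By the Lipschitz bound and the lower bound on the conformal factor, $S(x)$ lies in a compact set $K\subset\CO_0(p,q)$. Take $T$ from Lemma \ref{lem: positivity}.

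Restrict to a neighborhood of $x_0$ on which $E$ and $E'\circ u$ are within a small $\eps$ of $\mathrm{id}$. For a small vector $z$ put $u_z(x)=u(x+z)$, and define $S_z$ likewise. Then
\[
Du-Du_z=S-S_z+O(\eps|S-S_z|+|z|).
\]
By telescoping, $T(A,B)$ is a quadratic form in $A-B$ whose coefficients are polynomials in $A,B$. So for small $\eps$, Lemma \ref{lem: positivity} gives
\[
T(Du,Du_z)\ge c\,|Du-Du_z|^2-c'|z|^2 .
\]
Telescoping also shows that $u^*\xi-u_z^*\xi=\dr\vartheta$ with $|\vartheta|\le c'|u-u_z|$, and $|u-u_z|=O(|z|)$. The form $u^*\zeta-u_z^*\zeta$ is closed. Hence, for a cutoff function $\psi$, integration by parts gives
\[
\int\psi^2\,T(Du,Du_z)\le c'|z|\int|\psi|\,|D\psi|\,|Du-Du_z| .
\]
Together these two inequalities yield $\int\psi^2|Du-Du_z|^2\le c_\psi|z|^2$. So $Du\in W^{1,2}_{\mathrm{loc}}$.

\textbf{Step 2: the conformal factor.}
The rest is the classical argument, and we check that it applies at this regularity. All function spaces below are local. Write $u^*h=e^{2\phi}g$. The function $\phi$ and the matrices $A=Du$, $A^{-1}$ lie in the algebra $W^{1,2}\cap L^\infty$. Differentiating gives, almost everywhere,
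\begin{equation}\label{second derivatives}
\begin{gathered}
\dd_i\dd_ju^a+\Gamma'^a_{bc}(u)\,\dd_iu^b\,\dd_ju^c=\widetilde\Gamma^k_{ij}\,\dd_ku^a,\\
\widetilde\Gamma^k_{ij}=\Gamma^k_{ij}+\delta^k_i\dd_j\phi+\delta^k_j\dd_i\phi-g_{ij}g^{kl}\dd_l\phi .
\end{gathered}
\end{equation}
In terms of connection forms, $\widetilde\Gamma=A^{-1}\dr A+A^{-1}(u^*\Gamma')A$. The product rule in $W^{1,2}\cap L^\infty$ shows that $\dr\widetilde\Gamma+\widetilde\Gamma\wedge\widetilde\Gamma$ is the pullback of the curvature of $h$, conjugated by $A$. Take the Ricci contraction, and then the part that is trace-free with respect to $g$, denoted by a subscript $0$. We get, in distributions,
\[
(n-2)\,(\nabla\dr\phi-\dr\phi\otimes\dr\phi)_0=(\Ric_g-u^*\Ric_h)_0 .
\]
All terms lie in $W^{-1,2}+L^1$. By mollification, the identity can be tested against compactly supported functions in $W^{1,2}\cap L^\infty$. In particular it can be multiplied by $\sigma=e^{-\phi}$. The result is
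\begin{equation}\label{sigma}
\nabla\dr\sigma=\mu\,g+B,
\end{equation}
where $\mu$ is a distribution and the tensor $B$ is a smooth function of $(x,u,Du)$.

\textbf{Step 3: bootstrap.}
Differentiate \eqref{sigma}, commute covariant derivatives and take a trace. This expresses $(n-1)\,\dr\mu$ as a linear combination of $\nabla B$ and $\dr\sigma$ with smooth coefficients. So if $\dr\sigma\in L^s$, then $\dr\mu\in W^{-1,s}$, hence $\mu\in L^s$ and $\sigma\in W^{2,s}$. Starting from $s=2$ and using the Sobolev embedding, we get $\sigma\in W^{2,s}$ for all $s<\infty$. By \eqref{second derivatives}, also $u\in W^{2,s}$.

Suppose that $u,\sigma\in W^{k+1,s}$ for all $s<\infty$, where $k\ge1$. Then $B$ and $\mu$ lie in $W^{k,s}$. By \eqref{sigma} and \eqref{second derivatives}, $u,\sigma\in W^{k+2,s}$ for all $s<\infty$. Hence $u$ is smooth.
\end{proof}

The last assertion of Theorem \ref{C} now follows from the classical Liouville theorem for smooth conformal maps, which holds in every signature for $n\ge3$.

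\end{document}
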